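\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\conv}{\operatorname{conv}}

\title[Conic quadratic mixed 0-1 sets with bounds]{Convex hulls and compact formulations for conic quadratic mixed 0-1 sets with bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the convex hull of a diagonal conic quadratic constraint over $n$ binary and $m$ \emph{bounded} continuous variables. Earlier descriptions require unbounded continuous variables or $n=m=1$. For the unit box the hull is given by finitely many nested conic quadratic inequalities, which are separated by sorting. For arbitrary bounds we give an exact semidefinite formulation with one matrix of order $n+m+2$. For unbounded continuous variables we replace the $n!$ known inequalities by a conic quadratic formulation whose size is polynomial in the input length. Finally, we show that linear formulations of the binary case can require exponential size. This yields explicit polytopes with an exponential gap between linear and semidefinite extension complexity.

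\medskip\noindent
\textbf{Keywords:} Polymatroid, submodularity, second-order cone, convex hull, semidefinite optimization, extended formulations.
\end{abstract}

\maketitle

\section{Introduction}

Discrete mean-risk and robust optimization models are often built from the function
\[
f(x,y)=\sqrt{\sigma+\sum_{i\in N}c_ix_i+\sum_{j\in M}d_jy_j^2},
\]
where $x$ is binary, $y$ is continuous, $\sigma\ge0$ and $c,d>0$. For a mixed 0-1 set $X$, consider its epigraph and the rotated version
\begin{align*}
H_X&=\{(x,y,z): (x,y)\in X,\ f(x,y)\le z\},\\
R_X&=\{(x,y,w,z): (x,y)\in X,\ w,z\ge0,\ f(x,y)^2\le4wz\}.
\end{align*}
Let $\B=\{0,1\}^n$, $\D=\B\times\R^m_+$ and $\G=\B\times[0,1]^m$. Atamt\"urk and G\'omez (2020) describe $\conv(H_\D)$ and $\conv(R_\D)$ by $n!$ nonlinear polymatroid inequalities. For $H_\G$ they give valid inequalities, but obtain the hull only for $n=m=1$.

The goal here is to remove both the restriction to unbounded variables and the exponential size. We prove the following.
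\begin{enumerate}
\item For all $n$ and $m$, $\conv(H_\G)$ is described by an explicit finite family of conic quadratic systems, each of size $O(n+m)$. Separation takes $O((n+m)\log(n+m))$ operations (Proposition~\ref{prop:hull}).
\item For every box $\Y$, bounded or not, $\conv(H_{\B\times\Y})$ has an exact semidefinite formulation with one matrix of order $n+m+2$ and $O((n+m)^2)$ linear constraints (Proposition~\ref{prop:sdp}).
\item $\conv(H_\D)$ has an exact conic quadratic formulation whose size is polynomial in the input length (Proposition~\ref{prop:socp}).
\item The polyhedron $\conv(H_\B)$ can require $\Omega(2^{n/2}/n)$ inequalities in any linear extended formulation (Proposition~\ref{prop:lp}).
\end{enumerate}
The first three descriptions carry over to the rotated cone.

\subsection*{Literature review}
The hull of $H_\B$ follows from Edmonds (1970) and Lov\'asz (1983); see Atamt\"urk and Narayanan (2008). K{\i}l{\i}n\c{c}-Karzan et al.\ (2025) extend the theorem of Atamt\"urk and G\'omez to several general cones. Their constraints must be homogeneous, so for bounded variables they obtain a relaxation. Du et al.\ (2025) convexify a related set with free continuous variables. Atamt\"urk and Jeon (2019) and G\'omez (2021) treat indicator constraints, and the latter finds the bounded hull in the two-variable case. Since $f$ is submodular on $\G$, general methods for submodular minimization over continuous domains apply to it (Bach, 2019), but they give no explicit description.

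Our compact formulations use the scaling of Charnes and Cooper (1962) and products of bound constraints (Sherali and Adams, 1990). He et al.\ (2023) develop this combination for fractional programs. For submodular quadratic functions on a box, the semidefinite relaxation with such products is exact in dimension three and fails in dimension four (Burer et al., 2026). Our exactness proof therefore has to use the particular form of $f$.

Fawzi et al.\ (2015) ask for polytopes whose semidefinite formulations are much smaller than their linear ones. To our knowledge, only polynomial gaps have been proved (Fawzi et al., 2016). Our lower bound adapts the dimension argument of Shoup and Smolensky (1997). Related field-theoretic arguments appear in Fiorini et al.\ (2012) and Lee and Wei (2014).

\subsection*{Notation}
The index sets $N=\{1,\dots,n\}$, $n\ge1$, and $M$, $|M|=m$, are disjoint. Let $d(T)=\sum_{j\in T}d_j$ and $\sigma_k=\sigma+c_1+\dots+c_k$. The vector $e^k\in\B$ has ones in its first $k$ positions. A box is a set $\Y=\{y\in\R^m:\ell\le y\le u\}$ with $-\infty\le\ell_j<u_j\le\infty$.

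\subsection*{Outline}
Section~\ref{sec:prelim} collects preliminary facts. Section~\ref{sec:bounded} treats the unit box and Section~\ref{sec:sdp} arbitrary boxes. Section~\ref{sec:size} studies conic quadratic and linear formulations, with one proof deferred to Appendix~\ref{sec:app}. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Suppose $1=x_0\ge x_1\ge\dots\ge x_n\ge x_{n+1}=0$ and put $\lambda_k=x_k-x_{k+1}$. Then $x=\sum_{k=0}^n\lambda_ke^k$ is a convex combination. For a univariate function $\phi$, define the affine function
\begin{equation}\label{eq:L}
L_\phi(x)=\phi(\sigma)+\sum_{i\in N}\big(\phi(\sigma_i)-\phi(\sigma_{i-1})\big)x_i=\sum_{k=0}^n\lambda_k\phi(\sigma_k).
\end{equation}
For $\phi=\sqrt{\cdot}$, the inequality $L_\phi(x)\le z$ is the polymatroid inequality of this order. By \eqref{eq:L}, a sorted point that satisfies it lies in $\conv(H_\B)$.

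The convex hull of finitely many nonempty closed convex sets with a common recession cone is closed (Rockafellar, 1970, Corollary~9.8.1). Hence $\conv(H_{\B\times\Y})$ is closed for every box $\Y$.

The next statement is the scaling principle behind the results of Atamt\"urk and G\'omez (2020) and K{\i}l{\i}n\c{c}-Karzan et al.\ (2025).

\begin{proposition}[Scaling]\label{prop:scale}
Let $K\subseteq\R_+\times\R^p$ be a convex cone containing $0$, such that $(s,\xi)\in K$ and $0\le s'\le s$ imply $(s',\xi)\in K$. The convex hull of $\{(x,y,\xi):(x,y)\in X,\ (f(x,y),\xi)\in K\}$ is
\[
\{(x,y,\xi):\exists s\text{ with }(x,y,s)\in\conv(H_X),\ (s,\xi)\in K\}.
\]
\end{proposition}
\begin{proof}
The displayed set is convex and contains the original one. Conversely, write $(x,y,s)$ as a convex combination, with positive weights, of points $(x^k,y^k,s^k)\in H_X$. Put $\xi^k=(s^k/s)\xi$ if $s>0$ and $\xi^k=\xi$ otherwise. Then $(f(x^k,y^k),\xi^k)\in K$, and the $\xi^k$ average to $\xi$.
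\end{proof}

\section{The case of bounded continuous variables}\label{sec:bounded}

\subsection{Nested polymatroid inequalities}
Fix an order of $N$, written $1,\dots,n$ after relabeling, and a partition of $M$ into possibly empty blocks $T_1,\dots,T_{n+1}$. Put
\[
t_0=\sigma,\qquad t_k=t_{k-1}+c_k+d(T_k),\qquad s_0=\sqrt\sigma .
\]
The \emph{nested polymatroid inequality} requires that there exist $s_k,p_k,q_j$ such that, for $k=1,\dots,n$,
\begin{subequations}\label{eq:nested}
\begin{gather}
\sqrt{(s_{k-1}-p_k)^2+\sum_{j\in T_k}d_j(y_j-q_j)^2}
+\frac{\sqrt{t_{k-1}}\,p_k+c_kx_k+\sum_{j\in T_k}d_jq_j}{\sqrt{t_k}}\le s_k,\label{eq:na}\\
p_k\le\sqrt{t_{k-1}}\,x_k,\qquad q_j\le x_k\quad(j\in T_k),\label{eq:nb}
\end{gather}
and
\begin{equation}
\sqrt{s_n^2+\sum_{j\in T_{n+1}}d_jy_j^2}\le z.\label{eq:nc}
\end{equation}
\end{subequations}
This is a convex conic quadratic system of size $O(n+m)$.

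\begin{proposition}[Validity]\label{prop:valid}
Inequalities \eqref{eq:nested} are valid for $H_\G$.
\end{proposition}
\begin{proof}
For $(x,y,z)\in H_\G$, define $s_k\ge0$ by $s_k^2=s_{k-1}^2+c_kx_k+\sum_{j\in T_k}d_jy_j^2$. Then $s_k^2\le t_k$ and \eqref{eq:nc} holds. If $x_k=0$, take $p_k=0$ and $q_j=0$, so that \eqref{eq:na} is an equality. If $x_k=1$, take $p_k=s_{k-1}$ and $q_j=y_j$. Then \eqref{eq:nb} holds, and \eqref{eq:na} is the Cauchy--Schwarz inequality
\[
\sqrt{t_{k-1}}\,s_{k-1}+c_k+\sum_{j\in T_k}d_jy_j\le\sqrt{t_k}\,s_k.\qedhere
\]
\end{proof}

\subsection{Separation and convex hull}
Given $(\bar x,\bar y)\in[0,1]^{n+m}$, order $N$ so that $\bar x_1\ge\dots\ge\bar x_n$. Set $h_0=1$. For $k=1,\dots,n$ do the following.
\begin{enumerate}
\item Start with $T_k=\emptyset$, and define $h_k\ge\bar x_k$ by
\begin{equation}\label{eq:h}
t_k(h_k-\bar x_k)^2=t_{k-1}(h_{k-1}-\bar x_k)^2+\sum_{j\in T_k}d_j(\bar y_j-\bar x_k)^2 .
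\end{equation}
\item While the largest unassigned $\bar y_j$ exceeds $h_k$, add $j$ to $T_k$, update $t_k$, and recompute $h_k$ from \eqref{eq:h}.
\end{enumerate}
Put the indices that remain in $T_{n+1}$, and define
\[
g(\bar x,\bar y)=\sqrt{t_nh_n^2+\sum_{j\in T_{n+1}}d_j\bar y_j^2}.
\]
After sorting $\bar x$ and $\bar y$, this takes $O(n+m)$ arithmetic operations and square roots.

\begin{lemma}\label{lem:h}
For $k=1,\dots,n$ we have $\bar x_k\le h_k\le h_{k-1}$. Moreover, $h_k\le\bar y_j\le h_{k-1}$ for $j\in T_k$, and $\bar y_j\le h_k$ for $j$ in a later block.
\end{lemma}
\begin{proof}
By induction, $h_{k-1}\ge\bar x_k$ and every unassigned $\bar y_j$ is at most $h_{k-1}$. Since $t_k>t_{k-1}$, the initial value of $h_k$ lies in $[\bar x_k,h_{k-1}]$. Adding $j$ replaces $(h_k-\bar x_k)^2$ by a weighted average of itself and $(\bar y_j-\bar x_k)^2$. So the new $h_k$ lies between the old one and $\bar y_j$. The $\bar y_j$ are added in nonincreasing order, and hence the final $h_k$ is at most each of them. The last claim is the stopping rule.
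\end{proof}

\begin{proposition}[Convex hull of $H_\G$]\label{prop:hull}
We have
\[
\conv(H_\G)=\{(x,y,z)\in[0,1]^{n+m}\times\R: g(x,y)\le z\},
\]
and this set is described by the bounds and inequalities \eqref{eq:nested}. For a point outside it, a violated valid linear inequality is found in $O((n+m)\log(n+m))$ operations.
\end{proposition}
\begin{proof}
Fix $(\bar x,\bar y)$, use the order and blocks constructed above, and write $\bar g=g(\bar x,\bar y)$. We show that \eqref{eq:nested} forces $z\ge\bar g$ at $(\bar x,\bar y)$, and that $(\bar x,\bar y,\bar g)\in\conv(H_\G)$. With Proposition~\ref{prop:valid}, this proves both descriptions.

\emph{Lower bound.} For a given $k$, let
\[
\mu_0=\frac{h_{k-1}-\bar x_k}{h_k-\bar x_k},\qquad \mu_j=\frac{\bar y_j-\bar x_k}{h_k-\bar x_k}\quad(j\in T_k)
\]
if $h_k>\bar x_k$, and let all these numbers be $1$ otherwise. By Lemma~\ref{lem:h} they are at least $1$. By \eqref{eq:h}, $t_{k-1}\mu_0^2+\sum_{j\in T_k}d_j\mu_j^2\le t_k$. Therefore $\sqrt{t_k}$ times the first term of \eqref{eq:na} is at least
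\[
\mu_0\sqrt{t_{k-1}}(s_{k-1}-p_k)+\sum_{j\in T_k}d_j\mu_j(y_j-q_j).
\]
After this substitution, $p_k$ and $q_j$ have nonpositive coefficients in \eqref{eq:na}. Using \eqref{eq:nb} we obtain
\begin{equation}\label{eq:cut}
\sqrt{t_k}\,s_k\ge t_kx_k+\mu_0\sqrt{t_{k-1}}\big(s_{k-1}-\sqrt{t_{k-1}}\,x_k\big)+\sum_{j\in T_k}d_j\mu_j(y_j-x_k).
\end{equation}
Evaluate \eqref{eq:cut} at $(\bar x,\bar y)$ and suppose $s_{k-1}\ge h_{k-1}\sqrt{t_{k-1}}$, which holds for $k=1$. The right side is then at least $t_kh_k$. This follows from \eqref{eq:h} if $h_k>\bar x_k$, and from Lemma~\ref{lem:h} if $h_k=\bar x_k$. By induction $s_n\ge h_n\sqrt{t_n}$, and \eqref{eq:nc} gives $z\ge\bar g$.

For separation, note that \eqref{eq:nc} implies
\[
\bar g\,z\ge h_n\sqrt{t_n}\,s_n+\sum_{j\in T_{n+1}}d_j\bar y_jy_j .
\]
Eliminating $s_n,\dots,s_1$ with \eqref{eq:cut} takes $O(n+m)$ operations. The result is a valid linear inequality that forces $z\ge\bar g$ at $(\bar x,\bar y)$. If $\bar g=0$, use $z\ge0$ instead.

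\emph{Upper bound.} We construct a finitely valued random point $(\tilde x,\tilde y)\in\G$ with mean $(\bar x,\bar y)$ and $\E f(\tilde x,\tilde y)=\bar g$. Null events are discarded. Let $U$ be uniform on $[0,1]$, and let $\tilde x_k=1$ if $U<\bar x_k$ and $\tilde x_k=0$ otherwise. Starting from $\phi_0=1$, we define $\tilde y_j$ for $j\in T_k$ and $\phi_k\in[0,1]$ so that
\begin{equation}\label{eq:inv}
\begin{gathered}
\E\phi_k=h_k,\qquad \phi_k=1\text{ when }\tilde x_k=1,\\
t_k\phi_k^2=t_{k-1}\phi_{k-1}^2+c_k\tilde x_k+\sum_{j\in T_k}d_j\tilde y_j^2 .
\end{gathered}
\end{equation}
When $\tilde x_k=1$ we have $\phi_{k-1}=1$, and we set $\phi_k=\tilde y_j=1$. It follows that $\E[\phi_{k-1}(1-\tilde x_k)]=h_{k-1}-\bar x_k$. When $\tilde x_k=0$, set
\[
\phi_k=\phi_{k-1}\frac{h_k-\bar x_k}{h_{k-1}-\bar x_k},\qquad
\tilde y_j=\phi_{k-1}\frac{\bar y_j-\bar x_k}{h_{k-1}-\bar x_k},
\]
with $0/0=0$. If the denominator vanishes, then $\phi_{k-1}=0$ on this event. By Lemma~\ref{lem:h} these values lie in $[0,1]$. Their means are $h_k$ and $\bar y_j$, and \eqref{eq:h} gives \eqref{eq:inv}.

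Finally, set $\tilde y_j=\phi_n\bar y_j/h_n\in[0,1]$ for $j\in T_{n+1}$. Summing the last equation of \eqref{eq:inv} over $k$ gives $f(\tilde x,\tilde y)=\phi_n\bar g/h_n$, whose mean is $\bar g$. If $h_n=0$, then $f(\tilde x,\tilde y)=0=\bar g$.
\end{proof}

\subsection{Comparison with inequalities in the literature}
If $T_k=\emptyset$, then \eqref{eq:na}--\eqref{eq:nb} imply $s_k\ge s_{k-1}+(\sqrt{t_k}-\sqrt{t_{k-1}})x_k$. So for $T_{n+1}=M$, inequality \eqref{eq:nested} implies the inequality of Atamt\"urk and G\'omez (2020) for $H_\D$.

For $n=m=1$, the algorithm assigns $y$ to $T_1$ exactly when $y>x+(1-x)\sqrt{\sigma/(\sigma+c)}$. In that case
\[
g(x,y)=\sqrt{\sigma(1-x)^2+d(y-x)^2}+x\sqrt{\sigma+c+d}.
\]
This recovers their three-dimensional hull. They point out that this expression is not a valid lower bound outside its region. The variables $p_k$ and $q_j$ in \eqref{eq:nested} make it valid everywhere and leave it unchanged within the region.

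\subsection{The rotated cone}
Apply Proposition~\ref{prop:scale} with $K=\{(s,w,z)\ge0:s^2\le4wz\}$.

\begin{corollary}\label{cor:rot}
For every $X$, $\conv(R_X)$ consists of the points with $w,z\ge0$ and $s^2\le4wz$ for some $s$ such that $(x,y,s)\in\conv(H_X)$. In particular, $\conv(R_\G)$ is given by the bounds and $g(x,y)^2\le4wz$.
\end{corollary}

Additional continuous variables without upper bounds are handled in the same way, with $K$ a second-order cone intersected with the nonnegative orthant.

\section{The case of arbitrary bounds}\label{sec:sdp}

Let $\Y$ be a box, $H=H_{\B\times\Y}$, and $v=(v_0,x,y)$ with $v_0=1$. The \emph{bound factors} are $x_i$ and $1-x_i$, together with $y_j-\ell_j$ and $u_j-y_j$ for the finite bounds. Write each of them as $\alpha'v$, and let $\mathcal F$ be the set of these vectors $\alpha$. Introduce a symmetric matrix $V$, indexed by $\{0\}\cup N\cup M$, that stands for $vv'/z$:
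\begin{subequations}\label{eq:sdp}
\begin{gather}
\begin{pmatrix}z&v'\\ v&V\end{pmatrix}\succeq0,\qquad
\sigma V_{00}+\sum_{i\in N}c_iV_{ii}+\sum_{j\in M}d_jV_{jj}\le z,\label{eq:sa}\\
V_{ii}=V_{0i}\quad(i\in N),\qquad \alpha'v\ge0,\quad\alpha'V\hat\alpha\ge0\quad(\alpha,\hat\alpha\in\mathcal F).\label{eq:sb}
\end{gather}
\end{subequations}

\begin{proposition}[Semidefinite formulation]\label{prop:sdp}
If $\sigma>0$ or $0\notin\Y$, then $\conv(H)$ is the projection of \eqref{eq:sdp} onto $(x,y,z)$. If $\sigma=0$ and $0\in\Y$, the same holds after replacing $v_0=1$ by $0\le v_0\le1$.
\end{proposition}

\begin{proof}
Let $W$ be the projection with $v_0=1$. It is convex. It contains every point of $H$ with $z>0$, as $V=vv'/z$ shows. Assume $\sigma>0$ until Step~5, so that $\conv(H)\subseteq W$.

Call a point \emph{generic} if the $x_i$ are distinct and lie in $(0,1)$, and $y_j\notin\{0,\ell_j,u_j\}$ for all $j$. The other points lie on finitely many hyperplanes, and $W$ contains a generic point. So generic points are dense in $W$. As $\conv(H)$ is closed, it suffices to show that a generic $(\bar x,\bar y,\bar z)\in W$ belongs to $\conv(H)$. Relabel so that $\bar x_1>\dots>\bar x_n$. Reflecting coordinates of $y$ and of $\Y$, we may assume $\bar y>0$.

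\emph{Step 1: the cheapest decomposition along the chain.}
With $\lambda_k>0$ as in Section~\ref{sec:prelim}, let $y^0,\dots,y^n$ solve
\[
\min\Big\{\sum_{k=0}^n\lambda_kf(e^k,y^k):\ \sum_{k=0}^n\lambda_ky^k=\bar y,\ y^k\in\Y\Big\}.
\]
The objective is coercive and differentiable, and the constraints are linear. Put $r_k=f(e^k,y^k)$. It suffices to prove $\bar z\ge\sum_k\lambda_kr_k$.

Let $d_j\theta_j$ be the multiplier of the $j$th equation. The KKT conditions say that
\[
y_j^k=\eta_j(r_k),\qquad\text{where }\eta_j(s)=\min\{u_j,\max\{\ell_j,\theta_js\}\}.
\]
Since $\bar y_j>\max\{0,\ell_j\}$, we have $\theta_j>0$. Hence $\eta_j(s)/s$ is positive and nonincreasing for $s>0$. Put $\Sigma(s)=s^2-\sum_jd_j\eta_j(s)^2$. Then $\Sigma(s)/s^2$ is nondecreasing and $\Sigma(r_k)=\sigma_k>0$. Consequently $r_0<r_1<\dots<r_n$, and $\Sigma>0$ on $[r_0,r_n]$.

Define
\[
I_j=\{s\in(r_0,r_n):\ell_j<\theta_js<u_j\},\quad
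\beta_j=d_j\theta_j^2,\quad
\kappa(s)=1-\sum_{j:\,s\in I_j}\beta_j .
\]
Because $\ell_j<\bar y_j<u_j$, the interval $I_j$ is nonempty, and its left endpoint is $y_j^0/\theta_j$. On $(r_0,r_n)$ we have $\kappa(s)\ge\Sigma(s)/s^2>0$. Apart from finitely many points,
\[
\Sigma'(s)=2s\kappa(s),\qquad \frac{d}{ds}\Big(s-\sum_jd_j\theta_j\eta_j(s)\Big)=\kappa(s).
\]
The first formula gives $\int_{r_{i-1}}^{r_i}2s\kappa(s)\,ds=c_i$. Put $\pi_i=\int_{r_{i-1}}^{r_i}\kappa(s)\,ds$ and
\[
\psi(x,y)=r_0+\sum_{i\in N}\pi_ix_i+\sum_{j\in M}d_j\theta_j(y_j-y_j^0).
\]
The second formula gives $\psi(e^k,y^k)=r_k$. Thus $\psi(\bar x,\bar y)=\sum_k\lambda_kr_k$.

\emph{Step 2: coloring the intervals.}
We choose sets $C_j\subseteq[0,1)$ of measure $\beta_j$, each a finite union of intervals, so that $C_j\cap C_{j'}=\emptyset$ whenever $j\ne j'$ and $I_j$ meets $I_{j'}$. This is the usual greedy coloring of an interval graph. Process the $I_j$ by nondecreasing left endpoint. The earlier intervals that meet $I_j$ all contain a common point $s$ of $I_j$. Since $\kappa(s)>0$, their sets leave room for $C_j$.

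Fix a color $\omega\in[0,1)$. The intervals $I_j$ with $\omega\in C_j$ are disjoint. Cut the rest of $[r_0,r_n]$ at the points $r_k$, and discard pieces of length zero. This divides $[r_0,r_n]$ into segments with endpoints $r_0=a_0<a_1<\dots<a_P=r_n$ and lengths $b_p=a_p-a_{p-1}$. Attach an affine function to segment $p$:
\[
w_p=\begin{cases}y_j/\theta_j-a_{p-1}&\text{if the segment is }I_j\text{ with }\omega\in C_j,\\
b_px_i&\text{if it is a remaining piece of }[r_{i-1},r_i].\end{cases}
\]
An endpoint of $I_j$ inside $(r_0,r_n)$ equals $\ell_j/\theta_j$ if it is the left one, and $u_j/\theta_j$ if it is the right one. Therefore $w_p$ is a positive multiple of a bound factor for $p>1$, and so is $b_p-w_p$ for $p<P$.

\emph{Step 3: a polynomial identity.}
Let $r$ be an indeterminate. Expanding and using $a_{p-1}-r_0=b_1+\dots+b_{p-1}$ gives
\begin{multline}\label{eq:id}
\Big(r-r_0-\sum_pw_p\Big)^2+2\sum_{p<p'}(b_p-w_p)w_{p'}\\
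=(r-r_0)^2+\sum_p\big[(r-a_{p-1}-w_p)^2-(r-a_{p-1})^2\big].
\end{multline}
We integrate the right side over $\omega$, working modulo the polynomials $x_i^2-x_i$. The segment $I_j$ occurs for a set of colors of measure $\beta_j$. It contributes
\[
\beta_j\big[(r-y_j/\theta_j)^2-(r-y_j^0/\theta_j)^2\big]=d_jy_j^2-d_j(y_j^0)^2-2rd_j\theta_j(y_j-y_j^0).
\]
For a segment attached to $x_i$, the bracket in \eqref{eq:id} equals $x_i\int_{a_{p-1}}^{a_p}2(s-r)\,ds$. Almost every $s\in(r_{i-1},r_i)$ lies in such a segment for a set of colors of measure $\kappa(s)$. So these segments contribute
\[
x_i\int_{r_{i-1}}^{r_i}2(s-r)\kappa(s)\,ds=x_i(c_i-2r\pi_i).
\]
Finally, $(r-r_0)^2=r^2-2rr_0+\sigma+\sum_jd_j(y_j^0)^2$. The total is
\begin{equation}\label{eq:Phi}
r^2+f(x,y)^2-2r\psi(x,y).
\end{equation}
Only finitely many divisions occur as $\omega$ varies. By the left side of \eqref{eq:id}, the polynomial \eqref{eq:Phi} is thus, modulo $x_i^2-x_i$, a nonnegative combination of squares of affine functions and products of two bound factors.

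\emph{Step 4: linearization.}
Let $V$ satisfy \eqref{eq:sdp} at $\bar v=(1,\bar x,\bar y)$ and $\bar z$. Define a linear functional on quadratic polynomials in $(r,x,y)$ by
\[
r^2\mapsto\bar z,\qquad rv_a\mapsto\bar v_a,\qquad v_av_b\mapsto V_{ab}\qquad(a,b\in\{0\}\cup N\cup M).
\]
By \eqref{eq:sdp}, it vanishes on $x_i^2-x_i$ and is nonnegative on squares and on products of bound factors. It also maps $f^2$ to a number at most $\bar z$. Applying it to \eqref{eq:Phi} yields $2\bar z-2\psi(\bar x,\bar y)\ge0$, as required.

\emph{Step 5: the case $\sigma=0$.}
If $(x,y,z,V)$ satisfies \eqref{eq:sdp}, then $(x,y,z+\varepsilon V_{00},V)$ satisfies it for $\sigma=\varepsilon>0$. The hull for $\sigma=\varepsilon$ lies in the closed set $\conv(H)$, so letting $\varepsilon\to0$ gives $W\subseteq\conv(H)$. If $0\notin\Y$, all points of $H$ have $z>0$ and we are done.

If $0\in\Y$, the only point of $H$ with $z=0$ is the origin. It satisfies \eqref{eq:sdp} with $v_0=0$ and $V=0$. Conversely, a solution with $0<v_0\le1$ is $v_0$ times a point of $W$, so it lies in $\conv(H)$. A solution with $v_0=0$ has $x=0$ and $y$ in the recession cone of $\Y$, whence $y\in\Y$. It also has $y_j^2\le zV_{jj}$, so \eqref{eq:sa} gives $f(0,y)\le z$.
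\end{proof}

By Corollary~\ref{cor:rot}, $\conv(R_{\B\times\Y})$ has a formulation of the same size.

\section{Conic quadratic and linear formulations}\label{sec:size}

We now ask whether simpler cones suffice. The size of a conic quadratic formulation counts its variables, its linear constraints and the dimensions of its cones. Coefficients may be real. Let $\chi=\max\{\sigma,c_1,\dots,c_n\}/\min_ic_i$.

\begin{proposition}[Conic quadratic formulation]\label{prop:socp}
The set $\conv(H_\B)$ has an exact conic quadratic extended formulation of size $O(n^{9/2}\log(2n\chi))$. The same holds for $\conv(H_\D)$ and $\conv(R_\D)$, with an additional $O(m)$ term.
\end{proposition}

The construction and its proof are in Appendix~\ref{sec:app}. Although $\conv(H_\B)$ is a polyhedron, the nonlinear cones cannot be avoided. Take $\sigma=1$ and $c_i=2^{i-1}$, and consider the polytope
\[
P_n=\conv(H_\B)\cap\{z\le2^n\}\subset\R^{n+1}.
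\]

\begin{proposition}[Linear formulations]\label{prop:lp}
Every polyhedron with an affine image equal to $P_n$ has $\Omega(2^{n/2}/n)$ facets. The same holds for $\conv(H_\B)$ with these data.
\end{proposition}
\begin{proof}
The second claim follows from the first by adding one inequality. Let a polyhedron $Q$ with $q<2^n$ facets map onto $P_n$. The map is constant along the lineality space of $Q$. We may therefore assume $Q=\{w\in\R^k:Aw\le a\}$, where $A$ has $q$ rows and rank $k\le q$. Let $\xi$ list the entries of $A$ and $a$ and the coefficients of the affine function $z(w)$. It has at most $(q+1)^2$ entries.

For each $x\in\B$, the point $(x,\sqrt{1+c'x})$ is a vertex of $P_n$, and hence the image of a vertex of $Q$. By Cramer's rule, $\sqrt{1+c'x}=F(\xi)/G(\xi)$, where $F$ and $G$ are integer polynomials of degree at most $q+1$ and $G(\xi)\ne0$.

The number $1+c'x$ takes every value in $\{1,\dots,2^n\}$. Let $p_1,\dots,p_K$ be the primes in this range, and write $\sqrt{p_i}=F_i(\xi)/G_i(\xi)$. The $2^K$ products $\prod_{i\in I}\sqrt{p_i}$, for $I\subseteq\{1,\dots,K\}$, are linearly independent over $\mathbb Q$ (Besicovitch, 1940). Multiplying by $\prod_iG_i(\xi)$ shows that the numbers
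\[
\prod_{i\in I}F_i(\xi)\prod_{i\notin I}G_i(\xi)
\]
are independent too. They lie in the rational span of the monomials in $\xi$ of degree at most $K(q+1)$. Thus
\[
2^K\le\big(K(q+1)+1\big)^{(q+1)^2}\le2^{(2n+1)(q+1)^2}.
\]
Chebyshev's estimate $K=\Omega(2^n/n)$ completes the proof.
\end{proof}

Combining Propositions~\ref{prop:sdp}--\ref{prop:lp} gives the separation.

\begin{corollary}
The polytope $P_n$ has a semidefinite extended formulation with a block diagonal matrix of order $O(n^2)$, and a conic quadratic one of size $O(n^{11/2})$. Its linear extension complexity is $2^{\Theta(n)}$.
\end{corollary}

The upper bound on linear extension complexity holds because $P_n$ has $2^{n+1}$ vertices.

\begin{remark}
The lower bound concerns exact formulations and relies on the irrational vertices of $P_n$. It says nothing about approximations or about 0-1 polytopes.
\end{remark}

\section{Conclusions}\label{sec:concl}

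The convex hull of a diagonal conic quadratic constraint, or of its rotated version, has a small exact semidefinite formulation under any bounds on the continuous variables. On the unit box it also has an explicit conic quadratic description that is as easy to separate as the polymatroid inequalities.

We have not determined whether $\conv(H_\G)$ has a conic quadratic formulation of polynomial size, nor whether the factor $\log\chi$ in Proposition~\ref{prop:socp} can be removed. Our results do not cover indicator constraints $y_i\le x_i$, and we have not tested the inequalities computationally.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
Atamt\"urk, A. and G\'omez, A. (2020). Submodularity in conic quadratic mixed 0-1 optimization. \emph{Operations Research}, 68:609--630. arXiv:1705.05918.

Atamt\"urk, A. and Jeon, H. (2019). Lifted polymatroid inequalities for mean-risk optimization with indicator variables. \emph{Journal of Global Optimization}, 73:677--699.

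Atamt\"urk, A. and Narayanan, V. (2008). Polymatroids and mean-risk minimization in discrete optimization. \emph{Operations Research Letters}, 36:618--622.

Bach, F. (2019). Submodular functions: from discrete to continuous domains. \emph{Mathematical Programming}, 175:419--459.

Balas, E. (1979). Disjunctive programming. \emph{Annals of Discrete Mathematics}, 5:3--51.

Besicovitch, A. S. (1940). On the linear independence of fractional powers of integers. \emph{Journal of the London Mathematical Society}, 15:3--6.

Burer, S., Natarajan, K., and Willemsen, R. (2026). On the semidefinite representability of continuous quadratic submodular minimization with applications to pricing and moment problems. arXiv:2504.03996.

Ceria, S. and Soares, J. (1999). Convex programming for disjunctive convex optimization. \emph{Mathematical Programming}, 86:595--614.

Charnes, A. and Cooper, W. W. (1962). Programming with linear fractional functionals. \emph{Naval Research Logistics Quarterly}, 9:181--186.

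Du, G., Chen, R., and Wei, L. (2025). On the convexification of a class of mixed-integer conic sets. arXiv:2511.00452.

Edmonds, J. (1970). Submodular functions, matroids, and certain polyhedra. In \emph{Combinatorial Structures and Their Applications}, 69--87. Gordon and Breach.

Fawzi, H., Gouveia, J., Parrilo, P. A., Robinson, R. Z., and Thomas, R. R. (2015). Positive semidefinite rank. \emph{Mathematical Programming}, 153:133--177.

Fawzi, H., Saunderson, J., and Parrilo, P. A. (2016). Sparse sums of squares on finite abelian groups and improved semidefinite lifts. \emph{Mathematical Programming}, 160:149--191.

Fiorini, S., Rothvo\ss, T., and Tiwary, H. R. (2012). Extended formulations for polygons. \emph{Discrete \& Computational Geometry}, 48:658--668.

G\'omez, A. (2021). Strong formulations for conic quadratic optimization with indicator variables. \emph{Mathematical Programming}, 188:193--226.

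He, T., Liu, S., and Tawarmalani, M. (2023). Convexification techniques for fractional programs. arXiv:2310.08424.

K{\i}l{\i}n\c{c}-Karzan, F., K\"u\c{c}\"ukyavuz, S., Lee, D., and Shafieezadeh-Abadeh, S. (2025). Conic mixed-binary sets: convex hull characterizations and applications. \emph{Operations Research}. arXiv:2012.14698.

Lee, T. and Wei, Z. (2014). The square root rank of the correlation polytope is exponential. arXiv:1411.6712.

Lov\'asz, L. (1983). Submodular functions and convexity. In \emph{Mathematical Programming: The State of the Art}, 235--257. Springer.

Rockafellar, R. T. (1970). \emph{Convex Analysis}. Princeton University Press.

Sherali, H. D. and Adams, W. P. (1990). A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems. \emph{SIAM Journal on Discrete Mathematics}, 3:411--430.

Shoup, V. and Smolensky, R. (1997). Lower bounds for polynomial evaluation and interpolation problems. \emph{Computational Complexity}, 6:301--311.
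\par\endgroup

\appendix
\section{Proof of Proposition~\ref{prop:socp}}\label{sec:app}

By Proposition~\ref{prop:scale} it suffices to treat $H_\B$. We cover $H_\B$ by $O(n^2)$ conic quadratic representable subsets of $\conv(H_\B)$ and take the convex hull of their union.

\subsection*{Reduction}
Order the variables so that $c_1\ge\dots\ge c_n$, and split $H_\B$ according to the first index $i$ with $x_i=1$. The piece $x=0$ is a half-line. Piece $i$ is a set of the same form, with constant $\sigma+c_i$ and variables $x_j$, $j>i$. If no variables remain, it is also a half-line. After scaling, we may assume for each other piece that
\[
\sigma=1,\qquad \underline c\le c_j\le1,\qquad\text{where }\underline c=1/(2\chi).
\]
Fix such a piece, and reuse the notation $H_\B$, $N$ and $n$ for it. Put $\bar n=n+1$, $c_0=x_0=1$ and $t(x)=\sum_{j=0}^nc_jx_j\in[1,\bar n]$.

\subsection*{Two rational functions}
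Let $J=\lceil\frac12\sqrt{\bar n}\,\ln(160\chi^2\bar n^6)\rceil\ge2$. Then
\[
\varepsilon:=2e^{-2J/\sqrt{\bar n}}\le\underline c^2/(20\bar n^6).
\]
For $p=1,\dots,J$, put $\vartheta_p=(2p-1)\pi/(2J)$, $\gamma_p=\sin^2(\vartheta_p/2)$, $\delta_p=\frac12(-1)^{p-1}\sin\vartheta_p$ and $\Lambda_p(t)=1+\gamma_p(t-1)$. Define
\[
A(t)=\frac1J\sum_p\frac{t}{\Lambda_p(t)},\qquad D(t)=\frac1J\sum_p\delta_p\frac{t-1}{\Lambda_p(t)} .
\]
The function $A$ is a classical Pad\'e approximant of $\sqrt t$. For $t>1$ write $\zeta=(t+1)/(t-1)=\cosh\tau$ with $\tau>0$. Then $\sinh\tau=2\sqrt t/(t-1)$ and $\zeta-\cos\vartheta_p=2\Lambda_p(t)/(t-1)$. The Chebyshev polynomial $\mathcal T$ of degree $J$ satisfies $\mathcal T(\zeta)=\cosh J\tau$ and has the partial fraction expansions
\[
\frac{\mathcal T'(\zeta)}{\mathcal T(\zeta)}=\sum_p\frac1{\zeta-\cos\vartheta_p},\qquad
\frac1{\mathcal T(\zeta)}=\frac1J\sum_p\frac{2\delta_p}{\zeta-\cos\vartheta_p}.
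\]
Hence $A(t)=\sqrt t\tanh J\tau$ and $D(t)=1/\cosh J\tau$. Also $\tau=2\operatorname{artanh}(1/\sqrt t)\ge2/\sqrt t$. By continuity at $t=1$, on $[1,\bar n]$ we have
\begin{equation}\label{eq:AD}
A^2+tD^2=t,\qquad 0\le1-A/\sqrt t\le D\le\varepsilon .
\end{equation}

\subsection*{The formulation}
Fix $l\in\{0,\dots,n\}$. For each $p$, introduce a symmetric matrix $Y^p$ whose entry $Y^p_{ij}$ stands for $x_ix_j/\Lambda_p(t(x))$. For all $p$ and $i,j\in\{0,\dots,n\}$, impose
\begin{gather}
0\le Y^p_{ij}\le Y^p_{0i}=Y^p_{ii},\qquad Y^p_{0i}+Y^p_{0j}-Y^p_{ij}\le Y^p_{00},\label{eq:y1}\\
Y^p_{0i}+\gamma_p\sum_{k\in N}c_kY^p_{ik}=x_i,\qquad \sum_{k\in N}Y^p_{ik}=lY^p_{0i}.\label{eq:y2}
\end{gather}
Define the linear functions
\[
\hat A=\frac1J\sum_p\sum_{j=0}^nc_jY^p_{0j},\qquad \hat D_i=\frac1J\sum_p\delta_p\sum_{j\in N}c_jY^p_{ij}.
\]
Let $S_l$ be the set of $(x,z)$ with $x\in[0,1]^n$ and $\sum_{i\in N}x_i=l$ for which \eqref{eq:y1}--\eqref{eq:y2} have a solution satisfying
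\begin{equation}\label{eq:y3}
\sqrt{\hat A^2+\sum_{i=0}^nc_i\hat D_i^2}\le z .
\end{equation}
For binary $x$ with $l$ ones, the intended values of $Y^p$ are feasible and give $\hat A=A(t(x))$ and $\hat D_i=x_iD(t(x))$. By \eqref{eq:AD}, $S_l$ contains all points of $H_\B$ with $l$ ones.

\subsection*{The inclusion $S_l\subseteq\conv(H_\B)$}
Take $(x,z)\in S_l$ and relabel so that $x_1\ge\dots\ge x_n$. By Section~\ref{sec:prelim}, we must show $z\ge L_{\sqrt{\cdot}}(x)$. Put $x^*=e^l$, $x_0^*=1$, $t^*=t(x^*)$, $A^*=A(t^*)$, $D^*=D(t^*)$ and
\[
\Delta=\sum_{i>l}x_i=\sum_{i\le l}(1-x_i).
\]
We omit the superscript $p$ where it is fixed.

\emph{(a) The matrices are close to their values at $x^*$.}
The first equation of \eqref{eq:y2} gives $Y_{0i}\le x_i\le\bar nY_{0i}$. Subtracting it from the same equation for $i=0$ gives $Y_{00}-Y_{0i}\le1-x_i$. With \eqref{eq:y1}, these imply $|Y_{ij}-Y_{00}x_i^*x_j^*|\le2\Delta$ for all $i,j$. The equation for $i=0$ then yields $|Y_{00}\Lambda_p(t^*)-1|\le2n\Delta$. As $\Lambda_p\ge1$, we get $|Y_{ij}-x_i^*x_j^*/\Lambda_p(t^*)|\le2\bar n\Delta$. Therefore
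\[
|\hat A-A^*|\le2\bar n^2\Delta,\qquad|\hat D_i-x_i^*D^*|\le\bar n^2\Delta .
\]
By Cauchy--Schwarz, \eqref{eq:y3} and \eqref{eq:AD},
\[
z\sqrt{t^*}\ge A^*\hat A+D^*\sum_{i=0}^lc_i\hat D_i=t^*+A^*(\hat A-A^*)+D^*\sum_{i=0}^lc_i(\hat D_i-D^*).
\]
Dividing by $\sqrt{t^*}$ and using \eqref{eq:AD} again gives
\begin{equation}\label{eq:a}
z\ge\sqrt{t^*}-A^*+\hat A-3\varepsilon\bar n^3\Delta .
\end{equation}

\emph{(b) The cardinality equations create a margin.}
Let $\phi(t)=t/\Lambda_p(t)$, and let $\rho_i$ be the coefficient of $x_i$ in $L_\phi$. Since $\phi'=(1-\gamma_p)/\Lambda_p^2$, we have $\rho_i\ge(1-\gamma_p)c_i/\bar n^2$. Modulo the polynomials $x_i^2-x_i$,
\[
t(x)-\Lambda_p(t(x))L_\phi(x)=\sum_{1\le j<i\le n}\gamma_p(c_i\rho_j+c_j\rho_i)\,x_i(1-x_j).
\]
Indeed, the two sides have the same cross terms and vanish at the affinely independent points $e^0,\dots,e^n$. Replace each monomial by the corresponding entry of $Y$. By \eqref{eq:y2}, the left side becomes $\sum_{j=0}^nc_jY_{0j}-L_\phi(x)$.

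On the right, every term becomes nonnegative and every coefficient is at least $2\gamma_p(1-\gamma_p)\underline c^2/\bar n^2$. Keep only the terms with $j\le l<i$. The second equation of \eqref{eq:y2} gives
\[
\sum_{i>l}\sum_{j=1}^l(Y_{0i}-Y_{ij})=\sum_{i>l}\sum_{j>l}Y_{ij}\ge\sum_{i>l}Y_{0i}\ge\Delta/\bar n .
\]
The average of $2\gamma_p(1-\gamma_p)=\frac12\sin^2\vartheta_p$ over $p$ is $1/4$, because $J\ge2$. Averaging over $p$, we conclude that
\begin{equation}\label{eq:b}
\hat A\ge L_A(x)+\underline c^2\Delta/(4\bar n^3).
\end{equation}

\emph{(c) The margin absorbs the error.}
The function $E(t)=\sqrt t-A(t)$ takes values in $[0,\varepsilon\sqrt{\bar n}]$. So the coefficients of the $x_i$ in $L_E$ are at most $\varepsilon\sqrt{\bar n}$ in absolute value, and $L_E(x)\le E(t^*)+2\varepsilon\sqrt{\bar n}\,\Delta$. With \eqref{eq:a} and \eqref{eq:b},
\[
z\ge L_E(x)+L_A(x)+\Big(\frac{\underline c^2}{4\bar n^3}-5\varepsilon\bar n^3\Big)\Delta\ge L_{\sqrt{\cdot}}(x).
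\]

\subsection*{The union}
Over all pieces there are $O(n^2)$ sets $S_l$ and half-lines. They cover the original set $H_\B$ and lie in its convex hull, so the convex hull of their union is $\conv(H_\B)$. Each has a description of size $O(n^2J)$.

Use the disjunctive formulation (Balas, 1979; Ceria and Soares, 1999). That is, write $(x,z)$ as a sum of copies, one for each set, and multiply the constants in each description by nonnegative weights that sum to one. A copy with weight zero has $Y^p=0$, $x=0$ and $z\ge0$ by \eqref{eq:y1}--\eqref{eq:y3}. This is a recession direction of every set in the union, so the formulation is exact. Its size is $O(n^4J)=O(n^{9/2}\log(2n\chi))$. \qed

\end{document}
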